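# Buser's conjecture on Bers' constants, up to a polylogarithmic factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every hyperbolic surface of genus $g$ with $n$ cusps has a pants decomposition in which every curve has length at most $C\sqrt{g+n}\,\log^6(g+n)$. The best previous upper bounds were linear in the genus. Together with Buser's lower bound, this shows that Bers' constant in genus $g$ is $g^{1/2+o(1)}$. The same bound holds for arbitrary Riemannian metrics, with $\sqrt{g+n}$ replaced by the square root of the area.

## 1. Introduction

All surfaces are oriented, and $2g-2+n>0$. *Bers' constant* $B_{g,n}$ is the least number such that every complete finite-area hyperbolic surface of genus $g$ with $n$ cusps has a pants decomposition whose curves all have length at most $B_{g,n}$. Bers [Be] proved that it is finite. Buser proved that $B_{g,0}\ge\sqrt{6g}-2$ and conjectured that
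$$B_{g,n}=O(\sqrt{g+n});$$
see [Bu, Chapter 5], and [Gu] for a Riemannian variant.

**Previous results.** Buser [Bu] and Buser–Seppälä [BuS] proved linear upper bounds. The best general bound is Parlier's $B_{g,n}\le 2\pi(2g-2+n)$ [P1]. Balacheff and Parlier [BP] proved the conjecture for punctured spheres and for hyperelliptic surfaces. For Riemannian surfaces of area $A$, the diastolic inequality [BS] gives curves of length $O(\sqrt{(g+1)A})$ [BPS].

More is known for other measures of size. Chambers [Ch] found pants curves of *diameter* $O(\sqrt{g+n})$. Abadie [Ab] proved a logarithmic analogue of Bers' theorem for shear parameters. Parlier [P2] recently bounded the *sum* of the lengths on closed surfaces by $O((g\log g)^{3/2})$. As he points out there, the upper bounds for the maximal length have remained linear in the genus since the 1980s.

**New results.**

**Theorem 1.** There is a universal constant $C$ such that
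$$B_{g,n}\le C\sqrt{g+n}\,\log^6(g+n).$$
In particular, $\log B_{g,0}/\log g\to 1/2$ as $g\to\infty$.

Thus the exponent in Buser's conjecture is correct. We do not remove the logarithmic factor, so the exact form of the conjecture remains open. By Gauss–Bonnet, Theorem 1 is a special case of the following.

**Theorem 2.** Let $\Sigma$ be a closed Riemann surface of genus $g$ with $n$ points removed, carrying any smooth conformal metric of finite area $A$. Then $\Sigma$ has a pants decomposition in which every curve is freely homotopic to a loop of length at most $C\sqrt A\,\log^6(g+n)$, where $C$ is universal.

We deduce Theorem 2 in Section 7 from a statement about triangulations.

**Theorem 3.** Consider a simplicial triangulation of a closed connected surface by unit equilateral triangles, with $N$ vertices, all of degree at most $k_0$. Remove a small open disc around each vertex. The resulting surface can be cut along disjoint simple closed curves into spheres with at most three holes, so that every boundary curve of every piece is isotopic to a simple curve of length at most $C(k_0)\sqrt N\log^6N$.

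**Idea of the proof.** Take a ribbon graph of total length $W$ whose boundary curves, or *faces*, are shorter than $L$. Cutting an edge removes a pair of pants, but it may merge two faces into a longer one.

Distribute the faces among about $M=W/L$ bins of total length $O(L)$ each. Some two bins contain both sides of a fraction about $1/M^2$ of the edges. Cut all these edges. The affected faces still have total length $O(L)$, so a bounded number of further arcs split them into short faces again. Altogether only about $M^2\log N$ splitting arcs are needed. This is far less than $W$ once $L$ is somewhat larger than $\sqrt W$.

The splitting arcs must be short and disjoint. The way an arc reconnects the faces depends only on its endpoints, so we plan all the cuts first and draw the arcs afterwards. We draw them through a sorting network built from a few reserved handles (Section 3). What remains is a much shorter graph (Section 4). This works when the diameter is small, and a general surface is treated one scale at a time (Sections 5 and 6).

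Removing pants by cutting along arcs is the method of Buser's linear bound, and a spanning-tree model like ours is used in [P2]. We also use ball growing, as in [Aw], and a version of the cones of Elkin, Emek, Spielman and Teng [EEST].

## 2. Conventions

In Sections 2–6, $X$ is the surface with holes from Theorem 3, rescaled so that the edges of the dual graph have length $1$. Put
$$\Lambda=\log N,\qquad L=\sqrt N\,\Lambda^6 .$$
Constants, including those in $O(\cdot)$, depend only on $k_0$. There are finitely many triangulations for each $N$, so we assume throughout that $N$ is large.

**Cheap subsurfaces.** A compact subsurface of $X$, possibly empty or disconnected, is *cheap* if it can be cut along disjoint simple closed curves into spheres with at most three holes, all of whose boundary curves are isotopic in $X$ to simple curves shorter than $5L$. A subsurface obtained by gluing cheap subsurfaces along whole boundary components is cheap. We must show that $X$ is cheap.

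Let $\sigma$ be a properly embedded arc in a subsurface $S$. A regular neighbourhood of $\sigma$ and the boundary components it meets is a pair of pants. Removing it leaves, up to isotopy, $S$ cut along $\sigma$. We call the cut *admissible* if the boundary components involved, before and after the cut, are shorter than $5L$. An admissible cut removes a cheap pair of pants.

**Graphs.** Graphs in $X$ are finite, piecewise linear, embedded and disjoint from the holes. We write $|H|$ for the length of $H$, $\operatorname{diam}H$ for its intrinsic diameter, and $S(H)$ for a thin regular neighbourhood. The *faces* of $H$ are the boundary components of $S(H)$. The length of a face is that of the corresponding closed walk, so the face lengths add up to $2|H|$.

We will move graphs slightly and draw parallel copies of edges. This changes lengths by arbitrarily small amounts, for which all our estimates leave room.

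Cutting across all the edges, one at a time, shows that
$$|H|<L\ \Longrightarrow\ S(H)\text{ is cheap.}\tag{1}$$

If $T$ is a spanning tree of $H$, then $S(H)$ is the disc $S(T)$ with one *band* for each edge outside $T$. We call these edges bands too. The *co-core* of a band is the short arc across its middle. The arcs of $\partial S(T)$ between consecutive band ends are the *corners*. A *monogon* is a face made of one band side and one corner.

To *prune* a connected graph is to delete leaves repeatedly. This preserves $S(H)$ up to isotopy, and it increases neither the diameter nor any face length. Faces of a pruned graph do not backtrack.

**Lemma 4.** Suppose that cutting a connected graph at $\nu$ interior points of edges leaves trees of diameter at most $R$. Then the pruned graph has length at most $\nu R$.

*Proof.* The points divide the faces of the pruned graph into at most $2\nu$ non-backtracking paths in these trees. Each path has length at most $R$. ∎

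**Clusters and remainders.** The dual cells of the triangulation are called *tiles*. Each has at most $k_0$ sides and a small hole at its centre. A *cluster* $U$ is a union of tiles whose adjacency graph is connected, and its *radius* is the radius of that graph. Three tiles meet at each dual vertex, so $U$ is a subsurface.

We write $\partial U$ for the frontier of $U$ in $X$, which does not include the small holes. Let $\partial_+U$ be the union of the components of $\partial U$ of length at least $L$.

Let $H\subset U$ be a graph, possibly empty, with $H\cap\partial U=\partial_+U$. Each component of $\partial_+U$ gives one face outside $U$, called an *outer* face. The other faces are *inner*. We call $H$ a *remainder* of $U$ if

* **(R1)** every inner face is shorter than $L$, and
* **(R2)** the closure of $U\setminus S(H)$ is cheap.

Admissible cuts with endpoints on inner faces preserve (R2).

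## 3. Routing arcs through handles

In a surface made of a disc and bands, the *cost* of a path is the number of times it crosses the co-cores.

**Lemma 5.** There is a constant $c_0\geq 1$ with the following property. Put $Q=c_0\Lambda^3$. Let $S$ be a surface of genus $h\le N^2$ made of a disc $\Delta$ and $2h$ bands. Let $x_1,y_1,\dots,x_s,y_s$ be distinct interior points of its corners, and suppose that $h\ge c_0s\Lambda^2$. Then there are disjoint proper arcs $\sigma_i$ from $x_i$ to $y_i$ such that

1. each $\sigma_i$ has cost at most $Q$;
2. any two points of $S\setminus\bigcup\sigma_i$ are joined within it by a path of cost at most $Q$.

*Proof.* Assume $s\ge1$. Choose boundary points $x_i^-$ and $x_i^+$ immediately on either side of $x_i$. The $4s$ points $x_i,y_i,x_i^\pm$ are the *terminals*.

**Step 1: many small disjoint tori.** Divide the $4h$ band ends into $\lceil h/4\rceil\le h/3$ groups of at most $16$ consecutive ends. Cut each group off from $\Delta$ by a chord avoiding the terminals. This leaves a central disc and one peripheral disc for each group.

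The peripheral discs and the bands form a ribbon graph $G$ with at most $h/3$ vertices, of degree at most $16$. Cutting along an arc lowers the total genus by at most one, so $G$ has total genus at least $2h/3$.

Let $G'$ be obtained from $G$ by deleting at most $h/3$ edges, so that its total genus is at least $h/3$. Grow a ball about a vertex of $G'$ until the number of edges leaving it is at most half the number of its vertices. Each unsuccessful step multiplies its size by at least $33/32$, so its radius is $O(\Lambda)$. Remove the ball and repeat.

At most $h/6$ edges join different balls, so the subgraph induced on some ball has positive genus. Take a breadth-first spanning tree of that ball. Two of its other edges must have interlaced ends around the tree. These two edges, with the tree paths from their ends to the centre, form a subgraph with $O(\Lambda)$ vertices whose thickening is a one-holed torus.

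Delete the $O(\Lambda)$ edges of $G'$ incident to this subgraph, and start again. Beginning with $G'=G$, we obtain vertex-disjoint tori $G_1,\dots,G_m$ of this kind for any $m\le ch/\Lambda$, where $c>0$ is a constant.

Discard the bands not used by the $G_i$. Glue each $G_i$ back to the central disc along just one of its chords, and glue back all unused peripheral discs. The result $S^*$ is a disc $\Delta^*$ with $m$ one-holed tori attached along boundary arcs. Its interior embeds in $S$, and all terminals lie on its boundary.

**Step 2: junctions.** Let $\mathcal T$ be a tree of maximum degree at most $4$, to be specified in Step 3. Take $m=13|\mathcal T|$, where $|\mathcal T|$ is the number of nodes. Cut $\Delta^*$ along disjoint chords avoiding the terminals, called *doors*, into regions with adjacency tree $\mathcal T$, each carrying $13$ tori. To do so, thicken $\mathcal T$ to a disc, mark $13$ boundary arcs at each node, and identify this marked disc with $\Delta^*$.

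A region together with its tori is a *junction*. A junction $J$ has genus $13$. Its boundary is one circle, made of at most four doors and at most four other arcs. We claim:

> Any $13$ or fewer pairs of intervals of $\partial J$, all disjoint, can be joined by disjoint strips in $J$ foliated by arcs of cost $O(\Lambda)$.

Disjoint arcs realizing the pairing exist: choose them one at a time to be nonseparating, each lowering the genus by at most one. By the form of the $G_i$, the junction is the thickening of a ribbon graph with boundedly many edges, each of cost $O(\Lambda)$. There are finitely many such ribbon graphs and finitely many cyclic pairing patterns. Fix one drawing for each combination and thicken its arcs to strips. Then slide and widen their ends in a collar of $\partial J$ to match the given intervals. This adds a bounded number of turns around $\partial J$, which has cost $O(\Lambda)$. The claim follows.

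A *cable* is a family of parallel directed strands, ordered from left to right. A strip carries a cable and preserves its order. Give each cable passing through a door its own interval of that door. By the claim, a junction can divide its incoming cables into at most $13$ blocks of consecutive strands, and concatenate these blocks in any way into outgoing cables. Each passage of a strand costs $O(\Lambda)$.

**Step 3: sorting.** We implement quicksort with two recursively defined rooted trees of junctions. The root of each receives a cable of $k$ strands from its parent. If $k=1$, it simply sends the strand back. For $k>1$ they work as follows.

* $\mathrm{Split}(k)$ receives strands coloured red and blue, and returns a red cable and a blue cable, possibly empty. Its root sends the two halves of the cable to two Split children. It concatenates the two red cables they return, and likewise the two blue ones.
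* $\mathrm{Sort}(k)$ returns the strands in a prescribed order. Colour the first $\lfloor k/2\rfloor$ strands in that order red and the rest blue. The root sends the cable to a $\mathrm{Split}(k)$ child, sends the two resulting cables to two Sort children, and concatenates what they return.

The tree $\mathrm{Sort}(k)$ has $O(k\log k)$ nodes and depth $O(\log k)$. Each node handles at most $6$ blocks, and each strand makes $O(\log^2k)$ passages.

Let $\mathcal T$ be $\mathrm{Sort}(4s)$ with one new root above it. Then $m=O(s\Lambda)$, which Step 1 allows if $c_0$ is large.

Start a strand at each terminal, and first gather all the strands at the new root. To do this, each junction concatenates the cables gathered by its at most three children with those starting on its at most four other boundary arcs. This uses at most $7$ more blocks per junction. The root sends the gathered cable down to be sorted into the order
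$$x_1,y_1,\dots,x_s,y_s,\ x_1^-,x_1^+,\dots,x_s^-,x_s^+ .$$
In a small half-disc where the sorted cable re-enters the root, join the adjacent strands of $x_i$ and $y_i$ to form $\sigma_i$. Join the last $2s$ strands to a single point $z$. Every strand has cost $O(\Lambda^3)$.

From any point of $S\setminus\bigcup\sigma_i$, move towards $x_1$ without crossing a co-core until about to meet some $\sigma_i$. Follow that side of $\sigma_i$ back to $x_i^-$ or $x_i^+$, and then follow the strand from there to $z$. This path avoids all the arcs and has cost $O(\Lambda^3)$. Both conclusions therefore hold for $c_0$ large. ∎

## 4. Shortening a remainder

**Proposition 6.** There is a constant $c_1\ge1$ with the following property. Let $H$ be a nonempty connected remainder of a cluster $U$, and put $w=|\partial_+U|$. Suppose that $|H|\le W$ and $\operatorname{diam}H\le D$, where
$$D\ge1,\qquad W\ge L,\qquad WD\Lambda^5\le L^2 .$$
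Then $U$ has a connected remainder $H'$ with
$$\operatorname{diam}H'\le c_1\Lambda^3D,\qquad |H'|\le c_1w+c_1\Lambda^4\frac{WD}{L^2}\,W .$$

*Proof.* Put $M=W/L$ and $R=3D$. Then $1\le M\le L$ and $D\le L/\Lambda^5$. The required length bound is $O(w+DM^2\Lambda^4)$. We keep the name $H$ while modifying the graph.

**Step 1: protect the outer faces.** On each component of $\partial_+U$, of length $\ell$, mark $\lceil\ell/D\rceil$ equally spaced points. Subdivide $H$ so that these are vertices and all edges have length at most $D$. Push $H$ slightly into the interior of $U$ and choose a shortest-path spanning tree $T$.

Now add $\partial_+U$ back, with the marked points as its only vertices. Join each marked point to its pushed copy by a tiny edge, and add these edges to $T$.

The new inner faces bound discs and are shorter than $R$. So we have a remainder of length at most $3W$, in which $\operatorname{diam}T<R$ and all bands are shorter than $R$. The bands along $\partial_+U$ are called *protected*. There are $p\le 2w/D$ of them. Every other band has inner faces on both sides.

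Let $h$ be the genus of $S(H)$, so that $h=O(N)$.

**Step 2: reduce the number of bands to $O(p+h+M)$.** We prune at the start of this step and after each operation. None of the operations changes the genus.

Call an inner face *large* if its length is at least $L/2$, and *small* otherwise. While some unprotected band lies between two distinct small faces, delete it. These cuts are admissible and preserve (R1). At the end there are at most $12M$ large faces.

Consider the dual graph whose vertices are the faces and whose edges are the bands. It is connected, and by Euler's formula its cycle rank is $2h$. Choose a rooted spanning tree of it. Call a band *exceptional* if it is protected or lies outside this tree. There are at most $p+2h$ exceptional bands.

Every other band joins an inner face $F$ to its parent. Call this band a *petal* if $F$ is a monogon. Otherwise, $F$ is large, or $F$ borders an exceptional band, or $F$ is small and is joined to a child by an unprotected band. In the last case that child is large. Hence at most $3(p+2h)+24M$ bands are not petals.

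The two ends of a petal are consecutive around $S(T)$. The ends of the other bands therefore divide the petals into $O(p+h+M)$ consecutive runs. Apply the following operations for as long as possible.

* **(a)** Delete a petal of length at least $R$. The face on its other side now follows a path in $T$ instead of the petal, so it gets shorter.
* **(b)** Take consecutive petals $\alpha,\beta$, both shorter than $R$, and let $\tau$ be the corner between them. Replace them by one petal that follows $\alpha$, a parallel copy of $\tau$, and $\beta$. This amounts to cutting $S(T)$ along an arc parallel to $\tau$ that joins the two monogons. It merges these monogons and changes no other face.

Petals always stay shorter than $3R$, and their monogons shorter than $4R$. So these cuts are admissible and preserve (R1). At the end each run contains at most one petal, and all bands are shorter than $R$. The number of bands is now $O(p+h+M)$, which is less than $N^2$.

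To control the length, add to $|H|$ the total length of the corners outside the petals' monogons. This quantity starts at no more than $9W$, and it is not increased by (a), (b) or pruning. Thus the faces now have total length less than $19W$.

Cutting $H$ at the midpoints of all its bands gives a tree $T^+$ of diameter less than $2R$.

**Step 3: plan the cuts.** Put
$$r=\lceil 2(21M)^2\Lambda\rceil,\qquad s_0=12r,\qquad h_0=\lceil c_0s_0\Lambda^2\rceil,\qquad \lambda=3RQ .$$
Then $s_0=O(M^2\Lambda)$ and $h_0=O(M^2\Lambda^3)$. By the hypotheses, $\lambda=O(L/\Lambda^2)$ and $\lambda s_0=O(DM^2\Lambda^4)=O(W/\Lambda)$. Since $N$ is large,
$$\lambda<L/10,\qquad 2\lambda s_0\le W.\tag{2}$$

If $h<h_0$, then Lemma 4 gives $|H|=O(D(p+h+M))=O(w+DM^2\Lambda^3)$. Also $\operatorname{diam}H<2R$, so we can take $H'=H$.

Suppose that $h\ge h_0$. The intersection matrix of the bands is skew-symmetric of rank $2h$. It therefore has a nonsingular principal submatrix of size $2h$ and, by expansion of the Pfaffian, one of size $2h_0$. The corresponding $2h_0$ bands form with $S(T)$ a surface $S$ of genus $h_0$. These bands and the protected bands are *reserved*. All other bands are *free*.

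We plan a sequence of cuts of two kinds. The first is a cut along the co-core of a free band. We keep the two half-bands, so the total face length does not change.

The second is a *split*. It is specified by two new corner points $x,y$ on one current inner face. It replaces that face by the two faces $[x,y]\cup\sigma$ and $[y,x]\cup\sigma$, where $\sigma$ is an arc from $x$ to $y$ that will be chosen later. In an oriented surface, cutting along any such arc has this effect. For now we give $\sigma$ the *nominal length* $\lambda$, and measure faces accordingly.

The plan has at most $r$ rounds, each with at most $12$ splits. By (2), the total nominal face length stays below $20W$. At the start of each round, all inner faces have nominal length less than $L$. A round goes as follows.

1. Pack the inner faces greedily into bins, each of total nominal length less than $2L$, and all but the last of total at least $L$. There are at most $21M$ bins.
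2. Choose two bins, possibly equal, that together contain both sides of at least a fraction $(21M)^{-2}$ of the uncut free bands. Cut those bands one at a time. The affected faces have total nominal length less than $4L$ throughout.
3. While some inner face has nominal length $\ell\ge L$, split it at corner points $x,y$ such that $[x,y]$ has nominal length between $L/2$ and $L/2+2\lambda$.

The points in item 3 exist. Indeed, a face consists of intervals of corners separated by single pieces of nominal length at most $\lambda$: a band side, the boundary of a half-band, or a side of an earlier splitting arc.

The two faces created by a split have nominal lengths at most $L/2+3\lambda<L$ and at most $\ell-L/2+\lambda\le\ell-L/3$. So each split lowers the total length of the inner faces of length at least $L$ by at least $L/3$. This total starts below $4L$, so $12$ splits suffice.

After $r$ rounds, the number of uncut free bands is less than $N^2e^{-r/(21M)^2}\le1$. Thus the plan cuts every free band and uses $s\le s_0$ splits. All inner faces occurring in it have nominal length less than $4L$, and the final ones have nominal length less than $L$.

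**Step 4: carry out the plan.** Apply Lemma 5 to $S$ and the planned pairs of points. It gives disjoint arcs $\sigma_1,\dots,\sigma_s$, which avoid the co-cores of the free bands.

Cutting $S(H)$ along all co-cores gives a disc $P$, the thickening of $T^+$. The arcs meet $P$ in disjoint chords, at most $Q+1$ for each arc. Subdivide $T^+$ so that the chords end at vertices. After an isotopy of $P$ fixing its boundary, each chord runs along each edge of $T^+$ at most once. To see this, identify $P$ with a round disc in which the transversals to the edges are straight, and straighten the chords. Each $\sigma_i$ now has length less than $2R(Q+1)\le\lambda$.

The chords cut $P$ into thickened trees. Each of these trees contains at most one copy of any edge of $T^+$, since two copies are separated by a chord. A non-backtracking path in such a tree therefore projects to a path in $T^+$ without repeated edges. Hence these trees have diameter less than $2R$.

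Make the planned cuts in order. True lengths are at most nominal lengths, so every cut is admissible and the final inner faces are shorter than $L$. The resulting surface is the thickening of a graph $H''$. The outer faces have not been touched, so we can draw $H''$ in $U$ with $H''\cap\partial U=\partial_+U$. Thus $H''$ is a remainder.

The graph $H''$ consists of the trees above, glued at one point for each piece into which the arcs divide the reserved co-cores. There are at most $p+2h_0+sQ$ such points. By Lemma 5(2), any two points of $H''$ are joined by a path through $O(Q)$ of the trees. So $H''$ is connected and has diameter $O(RQ)=O(D\Lambda^3)$.

Let $H'$ be $H''$ pruned. Lemma 4 gives
$$|H'|\le 2R\,(p+2h_0+s_0Q)=O(w+DM^2\Lambda^4).\qquad∎$$

## 5. Partitioning a cluster

To apply Proposition 6 we need partitions whose boundary graph is short and also has small intrinsic diameter.

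**Lemma 7.** There is a constant $c_2\ge1$ with the following property. Let $1\le d\le D$ be integers. Let $U$ be a cluster of radius less than $D$, with $a$ tiles and $|\partial U|=b$. Then $U$ can be partitioned into clusters $U_i$ of radius less than $d$ such that the graph $\Gamma=\bigcup\partial U_i$ satisfies:

1. $|\Gamma|\le c_2(b+a\Lambda/d)$;
2. at most one component of $\Gamma$ has length at least $D$, and that component has diameter at most $c_2D$.

*Proof.* Fix a breadth-first tree of the tiles of $U$, rooted at a centre. Let $\rho(y)<D$ be the depth of a tile $y$.

During the construction each tile is *active*, *finished*, or part of the *trunk*. Initially all tiles are active. Finished tiles are grouped into clusters, and each trunk tile is a cluster by itself. We maintain two properties: the parent of a trunk tile is in the trunk, and the parent of an unfinished tile is unfinished.

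At any moment, let $\Gamma$ be the union of $\partial U$ and the frontiers of the clusters formed so far. Let $\Gamma_0\subset\Gamma$ be the union of the frontiers of the trunk tiles. It is empty, or connected of diameter $O(D)$. Distances to $\Gamma_0$ are measured in $\Gamma$ and may be infinite. A component of $\Gamma$ is *long* if its length is at least $D$. We use two moves.

**Cone move.** Choose an active tile $x$ of greatest depth. Let $\delta$ be the distance from $x$ in the adjacency graph of the active tiles. For active $y$, put
$$f(y)=\delta(y)+\rho(x)-\rho(y),\qquad V_t=\{y: f(y)\le t\}.$$
We have $f\ge\delta$, and $f$ does not increase along a shortest path towards $x$. So $V_t$ is a cluster of radius at most $t$. Its active neighbours lie in $V_{t+2}$. An unfinished child $z$ of a tile $y\in V_t$ is active and has $f(z)\le f(y)$, so it also lies in $V_t$. Therefore declaring $V_t$ a finished cluster preserves both properties.

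If $d\le4\Lambda$, take $t=0$. Otherwise, there are at least $d/2$ even integers in $[0,d)$. Since the number of tiles $\#V_t$ never exceeds $N$, one of them satisfies
$$\#V_{t+2}\le e^{2\Lambda/d}\,\#V_t\le(1+4\Lambda/d)\,\#V_t .$$
Finish $V_t$ for this $t$. In both cases the move adds at most $4k_0(\Lambda/d)\,\#V_t$ edges to $\Gamma$, and each new edge borders an active tile.

**Trunk move.** Suppose that an edge $e$ of a long component borders an active tile and has distance greater than $2D$ from $\Gamma_0$. Put that tile and all its ancestors in the trunk. None of them is finished, so this is possible. It adds at most $k_0D$ edges.

Charge this move to a connected set of $D$ edges of $\Gamma$ containing $e$, chosen before the move. These edges had distance greater than $D$ from $\Gamma_0$, and now have distance at most $D$. So no edge is charged twice, and each charged edge comes from $\partial U$ or from a cone move.

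**The construction.** In the first phase, make trunk moves for as long as possible. Each later phase consists of one cone move, followed by trunk moves for as long as possible. Stop when no active tile remains. The charging gives
$$|\Gamma|\le(1+k_0)(b+4k_0a\Lambda/d),$$
which proves the first assertion.

We claim that after each phase, every edge of a long component is within $4D$ of $\Gamma_0$. Count the edges of $\partial U$ as new in the first phase. At the end of a phase, each new edge borders an active tile or a trunk tile. If it lies in a long component, it is therefore within $2D$ of $\Gamma_0$. An older edge of a long component either was in a long component already, or was in a component of length less than $D$ that now touches a new edge. The claim follows by induction.

So every long component contains the connected graph $\Gamma_0$ and has diameter $O(D)$. This proves the second assertion. ∎

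## 6. Proof of Theorem 3

Put $K=\lceil c_1(c_2+3)\Lambda^3\rceil$.

**Proposition 8.** Let $D=K^j\le K\sqrt N$, with $j\ge0$. Let $U$ be a cluster of radius less than $D$, with $a$ tiles and
$$b=|\partial U|\le 2c_2N\Lambda/D .$$
If $\partial_+U$ is empty, then $U$ is cheap. Otherwise $U$ has a connected remainder $H$ with
$$\operatorname{diam}H\le KD,\qquad |H|\le(c_1+1)(b+a\Lambda/D).$$

*Proof.* We use induction on $j$. If $j=0$, then $U$ is a single tile. This is an annulus with short boundary, so it is cheap.

Let $j\ge1$, and apply Lemma 7 with $d=D/K$. Since $K\ge2c_2$,
$$|\Gamma|\le c_2(b+a\Lambda/d)\le 2c_2N\Lambda/d .$$
So the induction hypothesis applies to each $U_i$. Let $H_i$ be the resulting remainder, taken to be empty when $\partial_+U_i$ is empty.

Form $\Gamma\cup\bigcup H_i$, and push it slightly off the components of $\partial U$ shorter than $L$. This graph is a remainder of $U$. Indeed, each inner face is an inner face of some $H_i$, or runs along a component of some $\partial U_i$ or of $\partial U$ that is shorter than $L$. Up to isotopy, the complement of its neighbourhood consists of the cheap surfaces $U_i\setminus S(H_i)$ and of annuli along the short components of $\partial U$.

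Since $D\le L$, each nonempty $H_i$ meets $\Gamma$ only in its long component. The other components of $\Gamma$ can be discarded by (1). If nothing is left, then $\partial_+U$ is empty and $U$ is cheap. Otherwise we obtain a connected remainder $H^*$.

Each $H_i$ has diameter at most $Kd=D$. Hence
$$\operatorname{diam}H^*\le D^*:=(c_2+3)D .$$
Put $W=|H^*|$. Since $\sum|\partial U_i|\le2|\Gamma|$, the induction hypothesis gives $W=O(b+a\Lambda/d)$, with a constant independent of $j$. Therefore
$$W=O(\Lambda^3)\,(b+a\Lambda/D),\qquad WD^*=O(N\Lambda^4).\tag{3}$$

If $W<L$, then $\partial_+U$ is empty and $U$ is cheap by (1). Suppose that $W\ge L$. Since $L^2=N\Lambda^{12}$, Proposition 6 applies, and
$$\varepsilon:=c_1\Lambda^4\,WD^*/L^2=O(\Lambda^{-4}).$$
We obtain a connected remainder $H'$ with
$$\operatorname{diam}H'\le c_1\Lambda^3D^*\le KD,\qquad |H'|\le c_1|\partial_+U|+\varepsilon W .$$
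By (3), $\varepsilon W\le b+a\Lambda/D$ for large $N$. This completes the case where $\partial_+U$ is nonempty.

If $\partial_+U$ is empty, Proposition 6 has replaced the bounds $(W,D^*)$ by $(\varepsilon W,c_1\Lambda^3D^*)$. For large $N$ we have $\varepsilon\le1/2$ and $\varepsilon c_1\Lambda^3\le1$. So the length bound has at least halved, and the product of the two bounds has not increased. We can therefore apply Proposition 6 repeatedly until the length is less than $L$. Then $U$ is cheap by (1). ∎

To prove Theorem 3, apply Lemma 7 to $U=X$, with $D=N$ and with $d$ the power of $K$ in $[\sqrt N,K\sqrt N)$. Here $b=0$, so
$$|\Gamma|\le c_2N\Lambda/d<L .$$
Each $U_i$ satisfies the hypotheses of Proposition 8 and has $\partial_+U_i=\emptyset$, so it is cheap. By (1), $S(\Gamma)$ is cheap too. The surface $X$ is obtained by gluing $S(\Gamma)$ to slightly shrunken copies of the $U_i$. Hence $X$ is cheap. ∎

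## 7. Proof of Theorem 2

Let $ds$ be the complete hyperbolic metric of $\Sigma$, and write the given metric as $\varphi\,ds$. Then $A=\int\varphi^2\,dA_{\rm hyp}$.

**A triangulation of the thick part.** Remove the cusp neighbourhoods bounded by horocycles of length $1/2$. Around each simple closed geodesic shorter than $1/4$, remove the collar bounded by equidistant curves of length $1/2$. Call what is left $\Sigma_0$.

By the collar theorem [Bu, Chapter 4], the injectivity radius of $\Sigma$ is bounded below on $\Sigma_0$. The boundary curves of $\Sigma_0$ have curvature at most $1$ and disjoint collars of definite width. Thus $\Sigma_0$ has uniformly bounded geometry. As is standard, it then has a simplicial triangulation of bounded degree whose triangles are uniformly bi-Lipschitz to a fixed equilateral triangle. There are $O(g+n)$ triangles, and each boundary component has boundedly many edges.

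**Making the edges short on average.** We claim that the inclusion of the $1$-skeleton in $\Sigma$ is homotopic to a map $\psi$ for which the $\varphi\,ds$-lengths $\ell_e$ of the edges satisfy
$$\sum_e\ell_e^2=O(A).\tag{4}$$

Move each vertex $v$, independently, to the exponential $v'$ of a uniformly random tangent vector of length at most $1$. Replace each edge $e=uv$ by the hyperbolic geodesic $\gamma_e:[0,1]\to\Sigma$ from $u'$ to $v'$ in the corresponding homotopy class. Its speed is $O(1)$.

Lift to $\mathbb H^2$. For $t\ge1/2$ and fixed $u'$, the map $v'\mapsto\gamma_e(t)$ is a radial contraction by the factor $t$, so it is uniformly bi-Lipschitz on the bounded region concerned. For $t\le1/2$, exchange $u$ and $v$. The covering map has bounded multiplicity on this region, because the injectivity radius at $v$ is bounded below. So $\gamma_e(t)$ has bounded probability density on $\Sigma$, supported in a ball $B_e$ of bounded radius about $v$. By Cauchy–Schwarz,
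$$\mathbb E\,\ell_e^2=O\Big(\int_0^1\mathbb E\,\varphi(\gamma_e(t))^2\,dt\Big)=O\Big(\int_{B_e}\varphi^2\,dA_{\rm hyp}\Big).$$
The balls $B_e$ have bounded overlap. Summing over $e$ shows that (4) holds for some outcome.

**Passing to unit edges.** Put $\eta=\sqrt{A/(g+n)}$. Subdivide each edge $e$ into $m_e=1+\lfloor\ell_e/\eta\rfloor$ segments, and declare each segment to have length $1$. With a constant-speed parametrization, $\psi$ is $\eta$-Lipschitz. By (4), $\sum m_e^2=O(g+n)$.

Let $Z$ be a component of $\Sigma_0$, and let $G$ be its subdivided $1$-skeleton. Each triangle and each boundary component of $Z$ gives a cycle of $G$. Attach a disc to each of these cycles as follows. If the cycle has length $m$, the disc is a cylinder of $m\times m$ squares, each divided by a diagonal, closed at the far end by an $m$-gon with a zigzag triangulation.

This gives a closed triangulated surface with universally bounded degree and $N=O(\sum m_e^2)=O(g+n)$ vertices. Apply Theorem 3 to it. Then fill in all the holes, except for one at the far end of each disc attached to a boundary component of $Z$. The resulting surface is $Z$ with boundary collars added. It is cut into spheres with at most three holes, and each curve has a simple representative of length $O(\sqrt N\log^6N)$.

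We homotope each such representative into $G$. Consider one of its arcs in an attached disc of perimeter $m$. If the arc does not reach the middle of the cylinder, project it to the boundary of the disc. Otherwise its length is at least a constant times $m$. It is a simple arc in a disc with at most one hole, so it is homotopic, fixing its endpoints, to a boundary arc of length at most $m$. In both cases the length grows by at most a constant factor.

Applying $\psi$, we find that every curve is freely homotopic in $\Sigma$ to a loop of length
$$O(\eta\sqrt N\log^6N)=O(\sqrt A\,\log^6(g+n)).$$

Do this for every component $Z$. The curves obtained, including those of $\partial\Sigma_0$, cut $\Sigma$ into spheres with at most three holes or punctures. Merging each maximal disc bounded by one of the curves with the adjacent piece preserves this property, and leaves only annuli and pairs of pants. Discard the peripheral curves and keep one curve from each remaining isotopy class. This is the required pants decomposition. ∎
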